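\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theox}{Theorem}
\renewcommand{\thetheox}{\Alph{theox}}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corol}[prop]{Corollary}
\newtheorem{question}[prop]{Question}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\Ft}{{\mathbb F_2}}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Hof}{\mathrm{Hof}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ovl}{\overline}

\title{Hofer geometry and $C^0$ topology via $2$-adic barcodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
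We study two questions on the relation between the Hofer metric and the $C^0$ metric, on closed semipositive symplectic manifolds of dimension at least four. First, we show that the group of Hamiltonian diffeomorphisms contains $C^0$-balls of a fixed radius that lie arbitrarily far from the identity in the Hofer metric. This answers a question of Le Roux for all these manifolds. Second, we show that if the quantum cohomology has a field factor, then the homogeneous quasimorphisms that are both $C^0$-continuous and Hofer Lipschitz form an infinite-dimensional space. This answers the Entov--Polterovich--Py question under the hypothesis of the Entov--Polterovich construction, with no monotonicity or semi-simplicity. The main tool is a determinant inequality, which controls the variation of $2$-adic spectral invariants by the number of long bars in the mod $2$ barcode.
\end{abstract}

\tableofcontents

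\section{Introduction and overview of the results}

\subsection{Hofer geometry and $C^0$ topology}

Let $X=(X^{2n},\omega)$ be a closed connected symplectic manifold. The group $\Ham(X)$ carries the Hofer metric $d_{\Hof}$, which measures the size of Hamiltonians, and the metric $d_{C^0}(\phi,\psi)=\max_x d(\phi(x),\psi(x))$, which measures how far points move. Neither controls the other. The following two questions ask whether large Hofer distances can nevertheless be seen in the $C^0$-topology.

\begin{question}[Le Roux \cite{LR10}]\label{qLR}
Does the set $\{\phi: d_{\Hof}(\id,\phi)>A\}$ have non-empty $C^0$-interior for every $A>0$?
\end{question}

\begin{question}[Entov--Polterovich--Py \cite{EPP12}, in the form given in \cite{Kaw}]\label{qEPP}
Does $\Ham(X)$ admit a non-zero homogeneous quasimorphism that is $C^0$-continuous and Hofer Lipschitz?
\end{question}

A positive answer to the second question gives one to the first, and a positive answer to the first implies that $\Ham(X)$ has infinite Hofer diameter.

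Question \ref{qLR} was answered for $\R^{2n}$ in \cite{EPP12}, and for aspherical manifolds with unbounded spectral norm by Buhovsky--Humili\`ere--Seyfaddini \cite{BHS21}. Question \ref{qEPP} was answered for $S^2$ by Cristofaro-Gardiner--Humili\`ere--Mak--Seyfaddini--Smith \cite{CGHMSS}, for quadrics and three del Pezzo surfaces by Kawamoto \cite{Kaw22,Kaw}, and for $\mathbb CP^n$ by Kawamoto--Shelukhin \cite{KS}. The higher-dimensional results on Question \ref{qEPP} use monotonicity and semi-simplicity to obtain continuity. To obtain non-triviality, they use disjoint superheavy Lagrangians, found separately in each manifold. We remove all of these requirements.

\subsection{Main results}

We call $X$ \emph{semipositive} if there is no class $A\in\pi_2(X)$ with $\omega(A)>0$ and $2-n\le c_1(A)<0$. This includes all monotone, Calabi--Yau and symplectically aspherical manifolds, and all symplectic four-manifolds.

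\begin{theox}[Le Roux's question]\label{A}
Let $X$ be a closed semipositive symplectic manifold with $\dim X\ge4$. There exist $\phi\in\Ham(X)$ and $\delta,c,C>0$ such that, for all $k\ge1$ and all $\theta\in\Ham(X)$,
$$d_{C^0}(\theta,\phi^k)<\delta\quad\Longrightarrow\quad d_{\Hof}(\id,\theta)\ge ck-C .$$
\end{theox}

This is stronger than what Question \ref{qLR} asks for, since $\delta$ does not depend on $k$. In the next statement, $\Lambda$ is the universal Novikov field over $\mathbb C$.

\begin{theox}[Entov--Polterovich--Py question]\label{B}
Let $X$ be a closed semipositive symplectic manifold with $\dim X\ge4$, and suppose that $QH(X;\Lambda)$ has a field factor. Then the homogeneous quasimorphisms
$$\mu:\Ham(X)\to\R$$
that are both $C^0$-continuous and Hofer Lipschitz form an infinite-dimensional vector space.
\end{theox}

\begin{remark}
\begin{enumerate}
\item A field factor is the hypothesis under which Entov--Polterovich \cite{EP03,EP08} construct one quasimorphism on the universal cover $\widetilde\Ham(X)$. It holds for quadrics and Grassmannians \cite{Abr00} and for Fano hypersurfaces \cite{Sh16}. By an observation of McDuff \cite{EP08}, it also holds for one-point blow-ups of non-uniruled manifolds, such as $\T^4$ or a K3 surface.
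\item We do not settle Question \ref{qEPP} when there is no field factor, for instance for $\T^4$ itself.
\item Semipositivity is used only to have Floer theory over $\Z$. Bai--Xu \cite{BX} have constructed such a theory for all closed symplectic manifolds. We expect the proofs to extend to their setting, but we do not carry this out.
\end{enumerate}
\end{remark}

\subsection{Applications}

Let $\ovl\Ham(X)$ be the $C^0$-closure of $\Ham(X)$ in the homeomorphism group. For $h\in\ovl\Ham(X)$, put $E(h)=\liminf d_{\Hof}(\id,\theta)$, where $\theta\in\Ham(X)$ tends to $h$ uniformly. This is a lower bound for the Oh--M\"uller norm on the group of hameomorphisms \cite{OM07}.

\begin{corol}\label{C}
Let $X$ be as in Theorem \ref{A}.
\begin{enumerate}
\item The function $E$ takes arbitrarily large finite values, and the group of hameomorphisms has infinite diameter.
\item If $QH(X;\Lambda)$ has a field factor, then the continuous homogeneous quasimorphisms on $\ovl\Ham(X)$ form an infinite-dimensional space. Moreover, for every $d$ there is a map $\Z^d\to\Ham(X)$ that is a quasi-isometric embedding both for $d_{\Hof}$ and for the distance $E(g^{-1}h)$.
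\end{enumerate}
\end{corol}

\subsection{Strategy}

Kawamoto--Shelukhin \cite{KS} found that on $\mathbb CP^n$ the spectral invariants over $\Q$ and over $\Ft$ can be arbitrarily far apart. Y.~Sun \cite{Sun} interpolated between them, again on $\mathbb CP^n$, by letting the number $2$ carry an action $\eta>0$. We use Sun's filtration on a general $X$, in three steps.

\begin{enumerate}
\item We construct Hamiltonians whose spectral invariants for small $\eta$ and for large $\eta$ differ by a prescribed constant, up to a small error (Section \ref{sep}).
\item We show that a $C^0$-small Hamiltonian diffeomorphism has a bounded number of long bars mod $2$ (Lemma \ref{few}).
\item We show that only the long bars can make the determinant of the spectral invariants depend on $\eta$ (Lemma \ref{det}).
\end{enumerate}

The last two steps apply to every Hamiltonian that generates the given diffeomorphism. For this reason we need no information on $\pi_1(\Ham(X))$, and no $C^0$-continuity of the spectral norm.

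\section{Preliminaries}

From now on $X$ is semipositive and $n\ge2$.

\subsection{Coefficients and barcodes}

Let $\Z_{(2)}$ be the ring of rational numbers with odd denominator, and put
$$R=\Big\{\sum_i a_iT^{\lambda_i}:\ a_i\in\Z_{(2)},\ \lambda_i\in\R,\ \lambda_i\nearrow+\infty\Big\}.$$
Let $R_0\subset R$ be the subring where all $\lambda_i\ge0$, let $\Lambda_0=R_0/2R_0$, and let $F$ be the fraction field of $R$. Division with respect to the $2$-adic order of the leading coefficient shows that $R$ is a principal ideal domain, cf.\ \cite{HS95}. Its units are the series with odd leading coefficient. For $\eta>0$, the formula
$$v_\eta\Big(\sum_i a_iT^{\lambda_i}\Big)=\min_i\,(\lambda_i+\eta\,\mathrm{ord}_2\,a_i)$$
defines a valuation on $F$. We extend it to an algebraic closure $\ovl F$, and we denote the valuation ring by $O_\eta\subset\ovl F$. Note that
\begin{equation}\label{mono}
v_\eta(a)\text{ is non-decreasing in $\eta$ if $a\in R$, and constant if $a\in R^\times$.}
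\end{equation}

A \emph{complex} is a free $R_0$-module $\mathcal C$ with a finite basis $\{x_i\}$ and an operator $\partial$ with $\partial^2=0$. The \emph{level} of a chain with coefficients in $\ovl F$ is
$$\ell_\eta\Big(\sum_i a_ix_i\Big)=-\min_i v_\eta(a_i).$$
The same formula is used on duals, tensor products and exterior powers. Minimizing over representatives gives a level $c_\eta$ on $H(\mathcal C\otimes\ovl F)$, and hence on its top exterior power. We refer to \cite{UZ16} for this linear algebra, which needs only Gaussian elimination.

By the Smith normal form, $H(\mathcal C\otimes O_\eta)$ is the sum of a free module and of modules $O_\eta/T^{b_i}$, where $1\le i\le\operatorname{rank}\partial$ and $b_i\ge0$. We call the $b_i$ the \emph{$\eta$-bars}, and we put $\beta_\eta(\mathcal C)=\max_i b_i$. The cyclic summands of $H(\mathcal C\otimes\Lambda_0)$ are the \emph{mod $2$ bars}, the free summands being the infinite bars. We put
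$$N_t(\mathcal C)=\#\{\text{mod $2$ bars of length $>t$, including the infinite ones}\}.$$
This is the minimal number of generators of $T^tH(\mathcal C\otimes\Lambda_0)$. Since $\Lambda_0$ is a valuation ring, the minimal number of generators does not increase on passing to a finitely generated submodule.

\subsection{Spectral invariants and Entov--Polterovich quasimorphisms}

For a non-degenerate Hamiltonian $H$, let $\mathcal C(H)$ be the Floer complex over $R_0$. Its basis consists of the contractible one-periodic orbits, and a trajectory of energy $E$ is counted with weight $\pm T^E$. We write $\beta_\eta(H)$ and $N_t(H)$ for its invariants.

We use continuation maps, the PSS isomorphism $QH(X;R)\cong H(\mathcal C(H)\otimes R)$, the pair-of-pants product, the action of $QH(X;R_0)$, and Poincar\'e duality \cite{HS95,PSS96,MS04}. All of them are given by integer counts. Their usual action estimates therefore hold for every $\ell_\eta$, as in \cite[Section 2]{Sun}.

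Let $c_\eta(a,H)$ be the level of the PSS image of $a\in QH(X;\ovl F)$. Write $H\#G$ and $\ovl H$ for the Hamiltonians of the composed flow and of the inverse flow. Then $c_\eta(1,0)=0$, and
\begin{gather}
\int_0^1\min H_t\,dt\le c_\eta(a,H)-c_\eta(a,0)\le\int_0^1\max H_t\,dt,\label{stab}\\
c_\eta(a*b,H\#G)\le c_\eta(a,H)+c_\eta(b,G),\label{tri}\\
c_\eta(a,\ovl H)=\max_{b\neq0}\big(-v_\eta(\langle a,b\rangle)-c_\eta(b,H)\big),\label{dual}
\end{gather}
where $\langle\cdot,\cdot\rangle$ is the Poincar\'e pairing. These numbers extend continuously to all Hamiltonians. They depend only on the class of $H$ in
$$\mathcal G=\widetilde\Ham(X)\times\R,$$
where the second coordinate is the mean value of $H$.

For $\K=\Q$ or $\Ft$, let $c_\K(H)$ be the ordinary spectral invariant of the unit over $\K$. We put
$$|H|_\K=\max\{c_\K(H),c_\K(\ovl H)\},\qquad |H|_\eta=\max\{c_\eta(1,H),c_\eta(1,\ovl H)\}.$$
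These are pseudo-norms on $\mathcal G$, bounded by $\int_0^1\max|H_t|\,dt$. It is standard that $|\cdot|_\K$ is conjugation invariant, and that $|H|_\K$ is at most twice the displacement energy of the support of $H$ \cite{Ost03,EP03}.

\begin{lemma}\label{limits}
If $H$ is non-degenerate, then
$$\limsup_{\eta\to\infty}c_\eta(1,H)\le c_\Ft(H),\qquad \limsup_{\eta\to0}c_\eta(1,H)\le c_\Q(H).$$
\end{lemma}

\begin{proof}
Let $x$ be a cycle over $R$ that represents the unit, and let $\eps>0$. Lifting from $\Ft$, we find a chain $y$ over $R$ such that $x+\partial y=x_1+2x_2$, where $x_1$ has action at most $c_\Ft(H)+\eps$. The first claim follows, since $\ell_\eta(2x_2)\to-\infty$.

Over $\Q$ there is a chain $y$ such that $x+\partial y$ has action at most $c_\Q(H)+\eps$. We may discard all but finitely many terms of $y$. Then $2^j(x+\partial y)$ is defined over $R$ for some $j$, and $\ell_\eta(x+\partial y)\le c_\Q(H)+\eps+j\eta$.
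\end{proof}

The next lemma is the argument of Kislev--Shelukhin \cite{KiSh21}. For a non-zero idempotent $e\in QH(X;\ovl F)$, put $\gamma_\eta(e,H)=c_\eta(e,H)+c_\eta(e,\ovl H)\ge0$.

\begin{lemma}\label{torsion}
Let $a'\in QH(X;O_\eta)$ become a multiple of $e$ over $\ovl F$. There is a constant $C$, independent of $H$, such that $T^{\gamma_\eta(e,H)+C}a'$ annihilates the torsion of $H(\mathcal C(H)\otimes O_\eta)$. In particular,
$$\beta_\eta(H)\le\gamma_\eta(1,H)+C.$$
Likewise, the finite mod $2$ bars have length at most $c_\Ft(H)+c_\Ft(\ovl H)$.
\end{lemma}

\begin{proof}
Choose Floer classes $x$ for $H$ and $y$ for $\ovl H$, defined over $O_\eta$, that represent $T^{c_\eta(e,H)}e$ and $T^{c_\eta(e,\ovl H)}e$. Then $xy\in QH(X;O_\eta)$ equals $T^{\gamma_\eta(e,H)}e$ modulo torsion. Let $2^j$ annihilate the torsion of $H^*(X;\Z_{(2)})$, and hence that of $QH(X;O_\eta)$.

If $z$ is a torsion class for $H$, then $2^jyz=0$, so $2^j(xy)z=0$. Hence $2^jT^{\gamma_\eta(e,H)}a'z=0$. The products cost an arbitrarily small power of $T$, which we absorb in $C$. Over $\Lambda_0$ the quantum cohomology has no torsion, so there $C$ can be taken arbitrarily small.
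\end{proof}

\begin{lemma}[cf.\ \cite{EP03}]\label{EP}
If $e$ is the unit of a one-dimensional direct factor of $QH(X;\ovl F)$, then $\gamma_\eta(e,H)$ is bounded independently of $H$.
\end{lemma}

\begin{proof}
Given $b$, write $e*b=\lambda e$. Then $\langle e,b\rangle=\lambda\langle e,e\rangle$, and \eqref{tri} gives
$$c_\eta(b,H)\ge c_\eta(e,H)-v_\eta(\lambda)-c_\eta(e,0).$$
By \eqref{dual}, we get $\gamma_\eta(e,H)\le c_\eta(e,0)-v_\eta(\langle e,e\rangle)$.
\end{proof}

\subsection{Generating functions}\label{gf}

We use generating functions quadratic at infinity, and the Viterbo--Th\'eret uniqueness theorem \cite{Vit92,Th99}. Let $S$ be such a function on a closed connected manifold. Its sublevel sets define a barcode over $\K$. The first and the last infinite bar start at Viterbo's invariants $c_-(S)$ and $c_+(S)$, and the min-max value of $S$ over any single point of the base lies between these two numbers.

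Consider the image of the zero section under a Hamiltonian flow, with the generating function normalized by the action. Then $c_+$ is subadditive and $c_-$ is superadditive under composition of flows. We also use the following form of stability: if $|\partial_\tau S_\tau|\le\rho$ at all critical points of $S_\tau$, then the barcode of $S_\tau$ is $\rho$-Lipschitz in $\tau$.

Let $G$ be a compactly supported Hamiltonian on $T^*\T^n$, and let $(q,p)\mapsto(Q,P)$ be the lift of its time-one map to $\R^{2n}$. The graph of this lift has a generating function $\Sigma_G(Q,p;\xi)$ on $\T^n\times S^n$, where $S^n=\R^n\cup\{\infty\}$:
$$\partial_\xi\Sigma_G=0,\qquad P-p=\partial_Q\Sigma_G,\qquad q-Q=\partial_p\Sigma_G.$$
It is normalized to have critical value $0$ near $p=\infty$; see \cite{Vit23}. Signs are chosen so that $\Sigma_G=G$ when $G=G(p)$.

For $0<a<b$, the relative homology $H_*(\{\Sigma_G<b\},\{\Sigma_G<a\})$ is isomorphic to the Floer homology of the contractible orbits of $G$ in the action window $(a,b)$. These isomorphisms are compatible with changes of the window \cite{Vit96,MO97}.

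Finally, let $\sigma_\K(G)$ be the least $\sigma$ such that the infinite bars of $\Sigma_G$ start in $[-\sigma,\sigma]$ and its finite bars have length at most $\sigma$. By duality, $\sigma_\K(\ovl G)=\sigma_\K(G)$.

\section{Separating the characteristics}\label{sep}

\subsection{Statement and homogenization}

The goal of this section is the following.

\begin{prop}\label{indep}
For every $\kappa\in\R$ and $\eps>0$, there is a non-degenerate Hamiltonian $H$ on $X$ with
$$|H|_\Q<\eps,\qquad |H-\kappa|_\Ft<\eps .$$
Consequently, there are $0<\eta'<\eta$ with $|H|_{\eta'}<\eps$ and $|H-\kappa|_\eta<\eps$.
\end{prop}

We start from Viterbo's homogenization theorem \cite{Vit23}. Since the coefficient field matters here, we include a proof of the version that we need.

\begin{lemma}\label{fibre}
Let $S$ be a generating function on $B\times Y$, and let $b>0$. Suppose that for every $x\in B$, the restriction $S_x$ to $\{x\}\times Y$ has its infinite bars starting in $[a,a']$ and its finite bars of length at most $b$. Then the infinite bars of $S$ start in $[a-Cb,a'+Cb]$, and its finite bars have length at most $a'-a+Cb$. The constant $C$ depends only on $\dim B$.
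\end{lemma}

\begin{proof}
Let $E_W^s$ be the part of $\{S<s\}$ that lies over $W\subset B$. Call an open set $m$-\emph{good} if, for each of its open subsets $W$, the following maps vanish:
\begin{align*}
H_*(E_W^s,E_W^{-\infty})&\to H_*(E_W^{s+mb},E_W^{-\infty})&&\text{for } s+mb<a,\\
H_*(E_W^{\infty},E_W^s)&\to H_*(E_W^{\infty},E_W^{s+mb})&&\text{for } s>a'+b.
\end{align*}
Over a small neighborhood of $x$, the function $S$ is uniformly close to $S_x$. Such a neighborhood is therefore $2$-good, by the K\"unneth formula. A disjoint union of $2$-good sets is $2$-good. By the Mayer--Vietoris sequence, the union of an $m$-good set and an $m'$-good set is $(m+m')$-good.

Now $B$ is covered by $\dim B+1$ open sets, each of which is a disjoint union of small sets. Hence $B$ is $2(\dim B+1)$-good, and this implies the assertion about the bars.
\end{proof}

The following is a form of the Viterbo bound for tori, proved by Shelukhin \cite{She22}. The idea of using translations is due to Guillermou--Vichery \cite{GV}.

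\begin{lemma}\label{bound}
Let $S$ generate a Lagrangian $L\subset\T^n\times\{|p|\le\rho\}$ that is Hamiltonian isotopic to the zero section, and let $\pi:\T^n\to\T^n$ be a finite covering. Then the infinite bars of $\pi^*S$ start within $C\rho$ of $c_+(S)$, and its finite bars have length at most $C\rho$. The constant $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Put $S'_y(q;\xi,\xi')=S(\pi(q);\xi)-S(\pi(q)+y;\xi')$. As $L$ is embedded, the only critical value of $S'_0$ is $0$. At a critical point of $S'_y$ we have $|\partial_yS'_y|\le\rho$. So the barcode of every $S'_y$ is $\sqrt n\rho$-close to that of $S'_0$, and Lemma \ref{fibre} applies with base $y\in\T^n$.

After a change of variables, the total function $S'$ is the direct sum of $\pi^*S$ and $-S$. The function $-S$ has an infinite bar starting at $-c_+(S)$. By the K\"unneth formula, the barcode of $S'$ thus contains the barcode of $\pi^*S$, shifted by $-c_+(S)$.
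\end{proof}

Let $H$ be a compactly supported, one-periodic Hamiltonian on $T^*\T^n$, and let $\Sigma_j$ be the generating function of its time-$j$ map. Put $\ell_j^\pm(p)=c_\pm(\Sigma_j(\cdot,p;\cdot))$. The sequence $\ell^+_j(p)$ is subadditive, and $\ell_j^-(p)$ is superadditive. By Lemma \ref{bound}, their difference is bounded uniformly in $j$ and $p$. Hence
$$h_\K(p):=\lim_{j\to\infty}\frac{\ell_j^+(p)}j\qquad\text{satisfies}\qquad|\ell^+_j(p)-jh_\K(p)|\le C.$$
In particular $h_\K$, the \emph{homogenization} of $H$ over $\K$, is continuous and compactly supported.

Let $t=j/k\in(0,1]$, and let $f(p)$ be smooth and compactly supported. Let $G_{k,t,f}$ generate the flow of $-f$ for time $t$, followed by the flow of $H(k\tau,kq,p)$ for time $t$. Its generating function is $k^{-1}\Sigma_j(kQ,p;\xi)-tf(p)$. We apply Lemma \ref{bound} for each $p$, and then Lemma \ref{fibre} with base $S^n$. This gives
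\begin{equation}\label{homog}
\sigma_\K(G_{k,t,f})\le2t\max|h_\K-f|+C/k .
\end{equation}

\subsection{Dependence on the field}

An example of Laudenbach, explained by Wei \cite{Wei}, shows that the min-max value of a function quadratic at infinity can depend on the field. We need an example that comes from a Hamiltonian diffeomorphism, already for $n=2$. For a compactly supported Hamiltonian diffeomorphism $\psi$ of $T^*\T^n$, let $u_\K(\psi)$ be the min-max value of $\Sigma_\psi(0,0;\cdot)$.

\begin{lemma}\label{example}
There is $\psi$ with $u_\Q(\psi)\ne u_\Ft(\psi)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the complete graph on four vertices, with its three perfect matchings colored $1,2,3$. Mark an edge of color $2$. Let $\Gamma'$ be the graph with two vertices and three parallel edges $\theta_1,\theta_2,\theta_3$, and mark $\theta_1$. The edges of $\Gamma$ that are not of color $i$ form a $4$-cycle $Z_i$. The cycles $Z_1,Z_2,Z_3$ bound the three faces of an embedding $\Gamma\subset\R P^2$. Thus they are linearly independent over $\Q$, and their sum vanishes over $\Ft$.

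Draw $\Gamma$ in $\R^2\subset\R^n$, with the marked edge passing through infinity along the $q_1$-axis. It is obtained from this axis by subdividing edges and by adding edges that split a face. Start from the form $\mathcal Q=-q_1^2+q_2^2+\dots+q_n^2$, create a canceling pair of critical points for each of these operations, and rearrange the critical values. We get a Morse function $V$, equal to $\mathcal Q$ outside a compact set, with the following properties.
\begin{itemize}
\item Its critical points have index $0,1,2$ and values $-1,0,2$, respectively. They correspond to the vertices, the edges and the bounded faces. The marked edge carries two points of index $1$, one on each side of infinity.
\item The $1$-cycles of its Morse complex form $H_1(\Gamma)$. The Morse homology has rank one, and the class of a cycle is its coefficient on the marked edge.
\end{itemize}
Construct $V'$ from $\Gamma'$ in the same way.

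Let $z_1,z_2,z_3\in\R^2$ be unit vectors with sum zero. We apply compactly supported diffeomorphisms so that the index $1$ points of $V$ on the edges of color $i$ lie very near $z_i$, and those of $V'$ on $\theta_i$ lie very near $-z_i$. For a large number $M$, put
$$S(Q;q,p)=MV(q)+MV'(p)+p\cdot(Q-q).$$
The Morse complex of $S(0;\cdot)$ is the tensor product of the Morse complexes of $V$ and $V'$. In degree $2$, the generators of type $(0,2)$ or $(2,0)$ have value $M+O(1)$. A generator given by an edge of color $i$ and the edge $\theta_j$ has value close to $z_i\cdot z_j$. This is $1$ if $i=j$, and $-1/2$ otherwise.

The $2$-cycles below the level $M/2$ are the sums $\sum_i\zeta_i\otimes\theta_i$ with $\zeta_i\in H_1(\Gamma)$ and $\sum_i\zeta_i=0$. Such a cycle lies below the level $0$ if and only if each $\zeta_i$ is a multiple of $Z_i$. Over $\Q$, this forces the cycle to vanish. Over $\Ft$, the cycle $\sum_iZ_i\otimes\theta_i$ qualifies, and it generates the homology because $Z_1$ contains the marked edge. Hence the min-max value of $S(0;\cdot)$ is positive over $\Q$ and negative over $\Ft$.

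The Lagrangian generated by $S$ is the image of the graph of $M\,dV$ under a shear, so it is embedded. Outside a compact set it is the graph of the differential of a quadratic form $B(Q)$. Deforming $V$ and $V'$ linearly to $\mathcal Q$, we see that $S-B$ generates the image of the zero section under a compactly supported Hamiltonian isotopy. We rescale this isotopy, so that it can be transplanted to $T^*\T^n$, and let $\psi$ be its time-one map. By the uniqueness theorem, $u_\K(\psi)$ equals the rescaled min-max value of $S(0;\cdot)$, up to a constant that does not depend on $\K$.
\end{proof}

\begin{lemma}\label{amplify}
There is a compactly supported Hamiltonian on $T^*\T^n$ with $h_\Q\ne h_\Ft$.
\end{lemma}

\begin{proof}
Take $\psi$ from Lemma \ref{example}, with $\Sigma_\psi$ equal to a quadratic form outside a compact set. Let $0<2\eps<|u_\Q(\psi)-u_\Ft(\psi)|$. Choose a function $w$ on $\T^n$ that vanishes near $0$, and a compactly supported function $w'$ on $\R^n$ that is constant near $0$, such that
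\begin{align*}
w(Q)+\Sigma_\psi(Q,0;\xi)&\le\Sigma_\psi(0,0;\xi)+\eps,\\
w'(p)-w'(0)+\Sigma_\psi(0,p;\xi)&\ge\Sigma_\psi(0,0;\xi)-\eps .
\end{align*}
Let $H$ generate the time-one map of $w'(p)$, followed by $\psi$, followed by the time-one map of $w(q)\chi(p)$. Here $\chi$ is a cut-off function, equal to $1$ on a large ball.

The cut-off does not affect the trajectories that start on $\{p=0\}$, nor those that end on $\{Q=0\}$. So on each of these two slices, $\Sigma_1$ is equivalent to $w(Q)+\Sigma_\psi(Q,p;\xi)+w'(p)$. Put $m_j=c_-(\Sigma_j(0,\cdot\,;\cdot))$. The two inequalities above give
$$\ell_1^+(0)\le w'(0)+u_\K(\psi)+\eps,\qquad m_1\ge w'(0)+u_\K(\psi)-\eps .$$

View $\R^{2n}$ as the cotangent bundle of the $p$-space. Then $\Sigma_j(0,\cdot\,;\cdot)$ generates the image of the zero section $\{Q=0\}$ under the inverse of the lifted time-$j$ map. Hence $m_j$ is superadditive. The min-max value of $\Sigma_j(0,0;\cdot)$ lies between $m_j$ and $\ell_j^+(0)$, and so
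$$jm_1\le m_j\le\ell^+_j(0)\le j\ell_1^+(0).$$
It follows that $|h_\K(0)-w'(0)-u_\K(\psi)|\le\eps$ for both fields. Thus $h_\Q(0)\neq h_\Ft(0)$.
\end{proof}

\subsection{From $T^*\T^n$ to $X$}

Identify a neighborhood of a Lagrangian torus in a Darboux chart of $X$ with $U_3$, where $U_i=\T^n\times\{|p|<i\rho\}$. The following is a low-energy localization argument of a standard kind.

\begin{lemma}\label{local}
There is $\kappa_0>0$ such that every Hamiltonian $G$ supported in $U_1$ with $\max|G|<\kappa_0$ satisfies $|G|_\K\le2\sigma_\K(G)$, where the left-hand side is computed in $X$.
\end{lemma}

\begin{proof}
Fix an almost complex structure $J$. Choose $r>0$ so that every path crossing $U_2\setminus U_1$ passes through the centers of three balls of radius $r$, with disjoint closures in the interior of this collar. Let $3\kappa_0$ be smaller than the area of any non-constant $J$-sphere, and smaller than the area bound given by the monotonicity lemma for these balls.

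Let $\sigma>\sigma_\K(G)$. It suffices to prove $c_\K(G)\le2\sigma$, and we may assume that $\sigma<\kappa_0$. Let $f$ be a very small Morse function. Let $G'$ be a very small non-degenerate perturbation of $G$ that equals $f$ outside a small neighborhood of $U_1$. Consider the Floer trajectories of $G'$, and the continuation trajectories from $f$ to $G'$, of energy at most $3\kappa_0$.

We claim that \emph{each loop $u(s,\cdot)$ of such a trajectory either lies in $U_2$, or has length tending to $0$ with the size of the perturbations.} Otherwise, as there is no bubbling, we obtain in the limit a non-constant cylinder of energy at most $3\kappa_0$, which leaves $U_2$ and is $J$-holomorphic outside $U_1$. It cannot be a $J$-sphere, so it crosses the collar. Truncate it far out at both ends. Each of the two boundary loops is then close to an orbit in $U_1$ or to a point. So one of the three balls misses both loops, and this contradicts the monotonicity lemma.

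Call a capped loop \emph{local} if it is capped inside $U_3$, or if it is short and has a small cap. By the claim, our trajectories carry local capped loops to local capped loops, in both directions. So in any action window contained in $(\sigma,3\kappa_0)$, the local orbits span a direct summand of the Floer complex of $G'$.

A local short loop that leaves $U_2$ has action less than $\sigma$. Hence the trajectories of this summand stay in $U_2$. The same argument applies in $T^*\T^n$. By Section \ref{gf}, the summand therefore computes the homology of $\Sigma_G$ in the given window, up to an arbitrarily small shift.

Continuing the fundamental cycle of $f$, we represent the unit by a cycle of action less than $2\kappa_0$, all of whose terms of action greater than $\sigma$ are local. By the definition of $\sigma_\K(G)$, the map from the window $(\sigma,2\kappa_0)$ to the window $(2\sigma,2\kappa_0+\sigma)$ vanishes on the homology of the local summand. So the unit has a representative of action at most $2\sigma$.
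\end{proof}

\subsection{Proof of Proposition \ref{indep}}

\begin{proof}
Let $\mathcal N$ be the set of $g\in\mathcal G$ with the following property: for every $\eps>0$, there is $g'\in\mathcal G$ with $|g'|_\Q<\eps$ and $|g^{-1}g'|_\Ft<\eps$. Both pseudo-norms are conjugation invariant, so $\mathcal N$ is a normal subgroup. It is also closed for $|\cdot|_\Ft$. We have to show that it contains the constant Hamiltonians.

Take the Hamiltonian of Lemma \ref{amplify}. Rescaling $p$ and the Hamiltonian by the same factor, we may assume that it is supported very near the zero section and is much smaller than $\kappa_0$. Let $h\ne0$ be a mollification of $h_\Ft-h_\Q$. We first show that $h\in\mathcal N$.

Given $\eps>0$, choose finitely many small vectors $y_i$ and rational numbers $t_i>0$, with $\sum_i t_i=1$, such that
$$\Big|h(p)-\sum_it_i\,(h_\Ft-h_\Q)(p-y_i)\Big|<\eps .$$
For each field, choose a smooth function $f_\K$, supported near $0$, with $|f_\K-h_\K|<\eps$. Let $k$ be a large common denominator of the $t_i$. Let $g_{i,\K}\in\mathcal G$ be the class of $G_{k,t_i,f_\K}$, translated by $y_i$ in the variable $p$. By \eqref{homog} and Lemma \ref{local},
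$$|g_{i,\K}|_\K\le4t_i\eps+2C/k .$$
Moreover, $g_{i,\Q}$ is the product of $g_{i,\Ft}$ and the flow of $t_i(f_\Ft-f_\Q)(p-y_i)$. Hence, for large $k$, the element $g'=\prod_ig_{i,\Q}$ satisfies $|g'|_\Q<5\eps$, and it lies within $8\eps$ of the flow of $h$ for $|\cdot|_\Ft$. Thus $h\in\mathcal N$.

The time-one map of $h$ is not the identity. By Banyaga's theorem \cite{Ban78}, $\Ham(X)$ is simple and $\widetilde\Ham(X)$ is perfect. So $\mathcal N$ surjects onto $\Ham(X)$. Since the kernel of $\mathcal G\to\Ham(X)$ is central, $\mathcal N$ contains $[\mathcal G,\mathcal G]=\widetilde\Ham(X)\times\{0\}$.

As in \cite{Ost03}, take a Hamiltonian $K$ of mean value $-\kappa$ that is supported in a tiny ball. Then $K+\kappa\in\mathcal N$, while $|K|_\Ft$ is as small as we wish. Therefore $\kappa\in\mathcal N$. Non-degeneracy is achieved by a small perturbation, and the last assertion follows from Lemma \ref{limits}.
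\end{proof}

\section{Proof of Theorem \ref{A}}

\subsection{Barcodes of $C^0$-small diffeomorphisms}

The proof of the next lemma uses the doubling trick of \cite{BHS21}, together with Seyfaddini's use of a Morse function \cite{Sey13}. We use them only to count bars, and this requires no control of the actions.

\begin{lemma}\label{few}
There is a number $N=N(X)$ with the following property. For every $t>0$ there is $\delta>0$ such that $N_t(H)\le N$ for every non-degenerate $H$ whose time-one map $\psi$ satisfies $d_{C^0}(\id,\psi)<\delta$.
\end{lemma}

\begin{proof}
Let $N$ be the number of critical points of some Morse function on $X\times X$. Fix a generic almost complex structure $J$ on $X$, and let $\hbar>0$ be a lower bound for the areas of non-constant $J$-spheres. We may assume that $t<\hbar/4$ and, after a perturbation, that $(H,J)$ is regular.

The swap $(x,y)\mapsto(y,x)$ of $\mathbb C^n\times\mathbb C^n$ is unitary. Cutting off a quadratic Hamiltonian and rescaling, we find a small ball $B\subset X$ and an element $s\in\Ham(X\times X)$ of Hofer norm less than $t/8$ that equals the swap on $B\times B$. Put
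$$\Theta=s\circ(\psi\times\id)\circ s^{-1}\circ(\id\times\psi^{-1}).$$
Its Hofer distance from $\psi\times\psi^{-1}$ is less than $t/4$. Fix a smaller ball $B'\Subset B$. If $\delta$ is small, then $\Theta$ is the identity on $B'\times B'$. Moreover, $\Theta\to\id$ uniformly as $\delta\to0$.

Let $f$ be a Morse function on $X\times X$ with $N$ critical points, all of which lie in $B'\times B'$. Scale it so that $\max|f|<t/8$, and so that its time-one map $\phi_f$ is non-degenerate and has no other fixed points. Away from the critical points, $\phi_f$ moves every point by a definite distance. Thus $\Theta\circ\phi_f$ has exactly $N$ fixed points if $\delta$ is small. It is generated by a Hamiltonian $K$ with
$$\int_0^1\max\big|K_\tau-H_\tau\oplus\ovl H_\tau\big|\,d\tau<t/2.$$

For $J\times J$ there is no bubbling below the energy $\hbar$. Hence the Floer complexes of $K$ and of $H\oplus\ovl H$, and the continuation maps between them, are defined over $\Lambda_0/T^{\hbar/2}$, whether or not $X\times X$ is semipositive. It follows that multiplication by $T^t$ on
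$$\mathcal C(H)\otimes\mathcal C(\ovl H)\otimes\Lambda_0/T^{\hbar/2}$$
is homotopic to a map that factors through a free complex of rank $N$.

The complex $\mathcal C(\ovl H)\otimes\Lambda_0$ has a direct summand $\Lambda_0$, coming from an infinite bar. So $T^tH(\mathcal C(H)\otimes\Lambda_0/T^{\hbar/2})$ is generated by at most $N$ elements. Every mod $2$ bar of $H$ that is longer than $t$ contributes a non-zero cyclic summand to this module.
\end{proof}

\subsection{The determinant inequality}

\begin{lemma}\label{det}
Let $\mathcal C$ be a complex, and let $\Omega$ generate the top exterior power of the free $R$-module $H(\mathcal C\otimes R)/\mathrm{torsion}$. If $0<t<\eta'<\eta$, then
$$|c_\eta(\Omega)-c_{\eta'}(\Omega)|\le N_t(\mathcal C)\,\beta_\eta(\mathcal C).$$
\end{lemma}

\begin{proof}
Let $r$ be the rank of $\partial$ over $F$, and let $L_\eta$ be the sum of the $\eta$-bars. Then $L_\eta=-\ell_\eta(\wedge^r\partial)$.

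\emph{Step 1: $|c_\eta(\Omega)-c_{\eta'}(\Omega)|\le L_\eta-L_{\eta'}$.}
Let $Z\subset\mathcal C\otimes R$ be the kernel of $\partial$, and let $B\subset Z$ be the saturation of its image. Both are direct summands, since $R$ is a principal ideal domain. Let $\xi$ generate $\wedge^rB$. Let $\xi^*$ generate $\wedge^rZ^\perp$, where $Z^\perp$ is the annihilator of $Z$ in the dual module. Then $\wedge^r\partial=g\,\xi\otimes\xi^*$ with $g\in R$, and so
$$-L_\eta=-v_\eta(g)+\ell_\eta(\xi)+\ell_\eta(\xi^*).$$
By \eqref{mono}, each of the three terms on the right is non-increasing in $\eta$.

Lift $\Omega$ to a wedge product $\widetilde\Omega$ of cycles. Then $c_\eta(\Omega)=\ell_\eta(\xi\wedge\widetilde\Omega)-\ell_\eta(\xi)$. The element $\xi\wedge\widetilde\Omega$ generates the top exterior power of $Z$. Its coordinates therefore agree with those of $\xi^*$, up to signs and a common unit of $R$. By \eqref{mono} again,
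$$c_\eta(\Omega)=\ell_\eta(\xi^*)-\ell_\eta(\xi)+\text{const},$$
where the constant does not depend on $\eta$. Between $\eta'$ and $\eta$, the numbers $\ell(\xi)$ and $\ell(\xi^*)$ both decrease, by at most $L_\eta-L_{\eta'}$ in total. This proves Step 1.

\emph{Step 2: $L_\eta-L_{\eta'}\le N_t(\mathcal C)\beta_\eta(\mathcal C)$.}
The ring $R_0$ is local, so we can lift the Smith normal form of $\partial$ mod $2$. We obtain invertible matrices $P,P'$ and a matrix $M$ over $R_0$ with
$$P\,\partial\,P'=D+2M.$$
Here $D$ is diagonal, with an entry $T^b$ for each finite mod $2$ bar $b$, and zeros elsewhere. Since $v_\eta(2)=\eta$, the $\eta$-bars shorter than $\eta$ are exactly the mod $2$ bars shorter than $\eta$. The same holds for $\eta'$.

So the bars of length at most $t$ are the same in all three barcodes, and they cancel in $L_\eta-L_{\eta'}$. Let $r_0$ be their number. Then $2r\le\operatorname{rank}\mathcal C\le2r_0+2N_t(\mathcal C)$. Hence at most $N_t(\mathcal C)$ of the $\eta$-bars remain, and each has length at most $\beta_\eta(\mathcal C)$.
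\end{proof}

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $N$ from Lemma \ref{few}, and put $\eps=1/(4N+4)$. Take $H$ and $\eta'<\eta$ from Proposition \ref{indep}, with $\kappa=1$. Let $\phi$ be the time-one map of $H$. Fix $0<t<\eta'$, and take the corresponding $\delta$ from Lemma \ref{few}. Below, $C$ denotes constants that do not depend on $k$ or $\theta$.

Suppose that $d_{C^0}(\theta,\phi^k)<\delta$, and put $A=d_{\Hof}(\id,\theta)+1$. Let $G$ generate $\theta$, with $\int_0^1\max|G_\tau|\,d\tau<A$. The Hamiltonian $K=H^{\#k}\#\ovl G$ generates $\phi^k\theta^{-1}$, which is $\delta$-close to the identity. After a small perturbation, $K$ is non-degenerate and satisfies
$$N_t(K)\le N,\qquad|K-k|_\eta\le\eps k+A,\qquad|K|_{\eta'}\le\eps k+A .$$
By Lemma \ref{torsion}, we have $\beta_\eta(K)\le2\eps k+2A+C$. By \eqref{tri}, every class $a\neq0$ satisfies
$$|c_\eta(a,K)-c_\eta(a,0)-k|\le\eps k+A,\qquad|c_{\eta'}(a,K)-c_{\eta'}(a,0)|\le\eps k+A .$$

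Put $b=\dim H^*(X;\Q)\ge1$. Let $\Omega$ be the PSS image of a fixed generator of the top exterior power of $QH(X;R)/\mathrm{torsion}$. Taking determinants in the last two inequalities, and applying Lemma \ref{det} to $\mathcal C(K)$, we obtain
$$b\,(k-2\eps k-2A)-C\le c_\eta(\Omega)-c_{\eta'}(\Omega)\le N(2\eps k+2A+C).$$
By the choice of $\eps$, this gives $2(b+N)A\ge k/2-C$, which proves the theorem.
\end{proof}

\section{Proofs of Theorem \ref{B} and Applications}

\subsection{The inequality on the field factors}

Assume that $QH(X;\Lambda)$ has a field factor. The fields $\ovl F\subset\Lambda$ are both algebraically closed, so $QH(X;\ovl F)$ has a one-dimensional direct factor. Let $e_1,\dots,e_m$ be the units of all such factors. Their sum $e$ is Galois invariant, and therefore lies in $QH(X;F)$. Put
$$q_\eta(H)=\frac1m\sum_{i=1}^mc_\eta(e_i,H).$$

The bars of $\mathcal C(H)$ can be arbitrarily long, because of the other factors of the quantum cohomology. We remove those factors by taking a mapping cone.

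\begin{prop}\label{cone}
Let $0<2t<\eta'<\eta$. There is a constant $C$ such that, for every non-degenerate $H$,
$$|q_\eta(H)-q_{\eta'}(H)|\le C\,(1+N_t(H)).$$
\end{prop}

\begin{proof}
We clear denominators, and multiply by a power of $2$ to remove torsion. This gives $0\ne\lambda\in R_0$ and $a,a'\in QH(X;R_0)$ with
$$a+a'=\lambda,\qquad a*a'=0,\qquad a'=\lambda e\ \text{ over }F.$$
Let $\mathcal K$ be the cone of the chain map by which $a$ acts on $\mathcal C(H)$. With any coefficients, the homology groups $M$ of $\mathcal C(H)$ and $M'$ of $\mathcal K$ fit into an exact sequence
\begin{equation}\label{les}
M\xrightarrow{\ a\ }M\xrightarrow{\ i\ }M'\xrightarrow{\ j\ }M\xrightarrow{\ a\ }M .
\end{equation}
We will apply Lemma \ref{det} to $\mathcal K$. All constants below are independent of $H$.

\emph{Step 1: $N_{2t}(\mathcal K)\le2N_t(H)$.}
This is a case of the subadditivity of bar counts in \cite{BPPPSS}. Work over $\Lambda_0$. The module $j(T^tM')\subset T^tM$ is generated by $N_t(H)$ elements. So $T^tM'$ lies in the sum of $i(M)$ and a submodule with $N_t(H)$ generators. Multiplying by $T^t$ gives the claim.

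\emph{Step 2: $\beta_\eta(\mathcal K)$ is bounded.}
Work over $O_\eta$. By Lemmas \ref{torsion} and \ref{EP}, applied to each $e_i$, a fixed non-zero multiple of $a'$ annihilates the torsion of $M$. As $a+a'=\lambda$, there is a fixed $0\ne\nu\in O_\eta$ such that
\begin{equation}\label{kill}
\nu y=0\quad\text{for every torsion class $y\in M$ with $ay=0$.}
\end{equation}
Let $z\in M'$ be a torsion class. By \eqref{kill} we have $\nu j(z)=0$, so $\nu z=i(y)$ for some $y$. A non-zero multiple of $y$ lies in $aM$, so $a'y$ is a torsion class. It is annihilated by $a$, and hence by $\nu$. Therefore $\lambda\nu^2z=\nu\,i(a'y)=0$.

\emph{Step 3: the determinant over $\ovl F$.}
Let $W$ be the span of $e_1,\dots,e_m$. Over $\ovl F$, the sequence \eqref{les} becomes
$$0\to W\xrightarrow{\ i\ }H(\mathcal K\otimes\ovl F)\xrightarrow{\ j\ }W\to0 .$$
We claim that the levels induced on the subspace and on the quotient both differ from $c_\eta(\cdot,H)$ by a bounded amount. The maps $i$ and $j$ do not increase levels, so in each case only one inequality needs proof. We continue to take $M$ and $M'$ over $O_\eta$.

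Suppose that $w\in W$ and that $i(w)$ is represented by $z\in M'$. Then $j(z)$ is torsion, so $\nu z=i(y)$ with $y\in M$. The class $a'y\in M$ represents $\lambda\nu w$, which settles the case of the subspace. Next, suppose that $w\in W$ is represented by $y\in M$. Then $a'y$ represents $\lambda w$, and it lifts to $M'$ because $a$ annihilates it. This settles the case of the quotient.

By \eqref{tri}, the projections of $W$ onto the lines $\ovl Fe_i$ raise $c_\eta(\cdot,H)$ by a bounded amount. Let $\Omega_0$ be the element of the determinant line of $H(\mathcal K\otimes\ovl F)$ given by the basis $e_1,\dots,e_m$ in both copies of $W$. We conclude that
$$c_\eta(\Omega_0)=2m\,q_\eta(H)+O(1).$$
The same holds for $\eta'$.

\emph{Step 4: the determinant over $R$.}
Over $R$, the module $M'$ is an extension of $\ker a$ by $\operatorname{coker}a$, and PSS identifies these with modules that do not depend on $H$. Determinants of finitely generated modules over a principal ideal domain are multiplicative in exact sequences. Hence the generator $\Omega$ in Lemma \ref{det} can be taken to be $g_H\Omega_1$, where $\Omega_1$ is a fixed multiple of $\Omega_0$ and $g_H\in R$ is the order of the torsion submodule of $M'$.

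The element $g_H$ divides the product $g_0$ of the orders of the torsion submodules of $\ker a$ and $\operatorname{coker}a$. By \eqref{mono},
$$0\le v_\eta(g_H)-v_{\eta'}(g_H)\le v_\eta(g_0)-v_{\eta'}(g_0).$$
Thus $c_\eta(\Omega)-c_{\eta'}(\Omega)=2m\,(q_\eta(H)-q_{\eta'}(H))+O(1)$. The proposition now follows from Lemma \ref{det} and Steps 1 and 2.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}
By \eqref{tri} and Lemma \ref{EP}, the function $q_\eta$ is a quasimorphism on $\mathcal G$. Let $\zeta_\eta$ be its homogenization, which differs from it by a bounded amount. We have $\zeta_\eta(H+\kappa)=\zeta_\eta(H)+\kappa$ and $|\zeta_\eta(H)|\le|H|_\eta$. For $\eta'<\eta$, put
$$\mu_{\eta,\eta'}=\zeta_\eta-\zeta_{\eta'} .$$
This is a homogeneous quasimorphism on $\widetilde\Ham(X)$. By \eqref{stab}, it is bounded by the Hofer norm. Since it is homogeneous and the metric is bi-invariant, it is $1$-Lipschitz.

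\emph{Descent and continuity.}
By Proposition \ref{cone} and Lemma \ref{few}, there is $\delta>0$ such that $\mu_{\eta,\eta'}$ is bounded on the full preimage in $\widetilde\Ham(X)$ of the ball $\{d_{C^0}(\id,\cdot)<\delta\}$. Degenerate elements are covered by approximation. In particular, $\mu_{\eta,\eta'}$ is bounded on the central subgroup $\pi_1(\Ham(X))$. It therefore vanishes there and descends to $\Ham(X)$.

By Shtern's criterion, a homogeneous quasimorphism on a topological group is continuous as soon as it is bounded near the identity; see \cite{EPP12}. So $\mu_{\eta,\eta'}$ is $C^0$-continuous.

\emph{Infinite dimension.}
Suppose that the $\mu_{\eta,\eta'}$ span a finite-dimensional space, possibly zero. Choose a basis among them, and choose $t>0$ so that $2t$ is smaller than all the parameters that occur in this basis. Let $\mathcal S$ be the set of non-degenerate Hamiltonians whose finite mod $2$ bars all have length at most $t$.

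On $\mathcal S$ we have $N_t=\dim H^*(X;\Ft)$. So the basis elements are bounded on $\mathcal S$, by Proposition \ref{cone}. The Lipschitz constant is a norm on our finite-dimensional space, and all the $\mu_{\eta,\eta'}$ lie in its unit ball. Hence there is a single constant $C$ with
$$|\mu_{\eta,\eta'}(H)|\le C\qquad\text{for all $H\in\mathcal S$ and all $0<\eta'<\eta$.}$$

Now apply Proposition \ref{indep} with $\kappa=C+1$ and $2\eps<\min\{t,1\}$. The resulting Hamiltonian $H$ lies in $\mathcal S$, by Lemma \ref{torsion}. For the resulting parameters, we have $\mu_{\eta,\eta'}(H)>\kappa-2\eps>C$. This is a contradiction.
\end{proof}

\subsection{Proof of Corollary \ref{C}}

\begin{proof}
Theorem \ref{A} gives $ck-C\le E(\phi^k)<\infty$, which proves (1).

A $C^0$-continuous homogeneous quasimorphism on $\Ham(X)$ extends to a continuous homogeneous quasimorphism on $\ovl\Ham(X)$ \cite{EPP12}. Together with Theorem \ref{B}, this proves the first part of (2).

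For the second part, choose quasimorphisms $\mu_1,\dots,\mu_d$ as in Theorem \ref{B} and $\phi_1,\dots,\phi_d\in\Ham(X)$ such that $(\mu_i(\phi_j))$ is the identity matrix. By bi-invariance, the map
$$(k_1,\dots,k_d)\mapsto\phi_1^{k_1}\cdots\phi_d^{k_d}$$
is Lipschitz for $d_{\Hof}$, and hence for $E$. The value of $\mu_i$ on this product is $k_i+O(1)$. Since $\mu_i$ is both Hofer Lipschitz and $C^0$-continuous, $|\mu_i|$ is bounded by a multiple of $E$. This gives the lower bound for both distances.
\end{proof}

\end{document}
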